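\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Gl}{Gl}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\RG}{{\rm R}\Gamma}
\newcommand{\RH}{{\rm R}\Gamma_{\rm Hab}}
\newcommand{\qO}{q\Omega}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\sH}{\mathscr{H}}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{example}[subsubsection]{Example}
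\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{subsection}

\title{Habiro cohomology without inverting small primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Scholze asked whether $q$-de Rham cohomology has a version with coefficients in the Habiro ring $\varprojlim \Z[q]/(q;q)_n$. Wagner constructed one for smooth $\Z$-schemes $X$ on which all primes $p\le\dim(X/\Z)$ are invertible.

Our main result is a construction for all smooth $\Z$-schemes. It is functorial, and it gives a perfect complex whenever $X$ is proper over $\Z[1/N]$, with no condition on $N$. At every prime and near every root of unity it agrees with prismatic cohomology away from one cyclotomic divisor. It follows that the $q$-de Rham complex itself descends functorially to the Habiro ring. The main tool is a crystalline comparison over a $\Z$-flat divided power ring whose denominators are the Minkowski numbers.

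The fibers at roots of unity differ from Hodge cohomology by torsion, and there is an explicit contribution from the primes $p\le\dim(X/\Z)$. We prove that some such contribution is forced in dimension $p$, already for powers of an elliptic curve.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

Masullo \cite{Mas}, following a sketch of Berthelot, developed crystalline cohomology over divided power rings that may be flat over $\Z$. His stated motivation was to learn how much of integral $p$-adic Hodge theory survives when no prime is preferred. The basic global object in that theory is the $q$-de Rham complex $\qO$ over $\Z[[q-1]]$ (\cite{Sch17}, \cite[\S16]{BS}, \cite[App.\,A]{Wag}), whose $p$-completion is a prismatic complex for each $p$. This still prefers the point $q=1$. Scholze asked (see \cite[Question 1.1]{Wag}) for a version over the Habiro ring
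$$\HH=\varprojlim_n\Z[q]/(q;q)_n,\qquad (q;q)_n=(1-q)(1-q^2)\cdots(1-q^n),$$
in which all primes and all roots of unity are on the same footing.

In relative dimension $0$ the answer is the Habiro ring of a number field, due to Garoufalidis, Scholze, Wheeler and Zagier \cite{GSWZ}. Wagner \cite{Wag} showed that a modification of $\qO$ along $q=1$ descends to $\HH$ whenever the Hodge filtration admits a suitable $q$-deformation. He built such a deformation functorially for smooth $X$ on which every prime $p\le\dim(X/\Z)$ is invertible, and also from a choice of lift to the sphere spectrum \cite{Wagku}. The resulting functor on smooth schemes carries no information at the small primes, even when $X$ has good reduction there. Wagner also proved that the $q$-Hodge complex, with its expected reductions, cannot be made functorial on all smooth $\Z$-algebras \cite[Thm.\,5.1]{WagW}. Scholze's analytic theory \cite{Sch25} does see small primes, but its coefficient ring is an analytic variant of $\HH$, and at roots of unity it gives infinitesimal cohomology; see \cite[\S1.3]{Wag}.

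In this paper we remove the condition on small primes, while keeping the ring $\HH$, functoriality and finiteness.

\subsection{Two lattices}

Put $\mu=q-1$. Over $\Q$ the $q$-de Rham complex is $\Omega^*[[\mu]]$, and the modification in question allows $i$-forms to have a pole of order $i$ along $\mu=0$. To do this integrally one would like a natural isomorphism $\qO/\mu^n\simeq\Omega^*[\mu]/\mu^n$. This is what Wagner uses, and it is available once the primes $p\le n$ are inverted.

We use two lattices built from the Minkowski numbers $b_0,b_1,b_2,\ldots=1,2,24,48,5760,\ldots$:
$$B=\prod_{k\ge0}\Z\,\frac{\mu^k}{b_k}\subset\Q[[\mu]],\qquad
L=\bigoplus_{k\ge1}\Z\,\frac{b_{k-1}}{\mu^{k}}\subset\Q((\mu))/\Q[[\mu]].$$
The first is a $\Z$-flat divided power ring, and over it $\qO$ becomes crystalline cohomology in the sense of \cite{Mas}. Extending scalars to $B$ would discard most of what $\qO$ knows. The second lattice is the residue dual of the first. It is a $B$-module, so $\qO\otimes L\simeq\Omega^*\otimes L$, and yet it consists of polar parts with \emph{integer} coefficients. So we can enlarge $\qO$ inside $\qO[1/\mu]$ by allowing exactly those polar parts that lie in $L$ and obey the Hodge condition. No prime has to be inverted for this.

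\subsection{Results}

Let $\Phi_m$ be the $m$th cyclotomic polynomial and $\HH_N=\varprojlim\Z[1/N][q]/(q;q)_n$. In Theorem \ref{main} we construct a functor $X\mapsto\RH(X)$ on all smooth separated $\Z$-schemes of finite type. If $X$ has relative dimension at most $d$, then:
\begin{itemize}
\item[(i)] if $X$ is proper over $\Z[1/N]$, then $\RH(X)$ is a perfect complex over $\HH_N$;
\item[(ii)] the completion at $q=1$ receives a map from $\RG(X,\qO)$ whose cone is killed by $\mu^d$;
\item[(iii)] for every prime $p$ and every $e$ prime to $p$, the $(p,\Phi_e)$-adic completion receives a map from prismatic cohomology, pulled back along $q\mapsto q^e$, whose cone is killed by $\Phi_e^d$;
\item[(iv)] the fiber at a primitive $m$th root of unity, with $m$ inverted, is built from the sheaves $\Omega^i_X$ and explicit torsion sheaves at the primes $p\le d$.
\end{itemize}
A variant has completion at $q=1$ exactly equal to $\RG(X,\qO)$ (Corollary \ref{descent}). For proper $X$, either version recovers the \'etale cohomology with $\Z_p$-coefficients, torsion included, at every prime of good reduction (Corollary \ref{etale}). There are also products, in a graded form: $\RH(X)$ agrees up to bounded torsion with the terms of weight $\ge d$ of a functorial graded $E_\infty$-algebra (Proposition \ref{products}).

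Extra torsion as in (iv) cannot be avoided. In Theorem \ref{nogo} we find, for each $p$, an elliptic curve $E$ such that no functor agreeing with ours away from the closed point $(p,q-1)$ has free cohomology on all of $E^0,E^1,\dots,E^p$. The reason is that the iterated integral $(\int\omega)^p/p!$ between two congruent points need not be divisible by $p^p$.

\begin{remark}
When $d!$ is invertible on $X$, our modification at $q=1$ reduces to the pullback construction in \cite[\S1.3]{Wag}, which was our starting point. We pass to the other roots of unity by a direct fracture square, using Frobenius as in \cite{GSWZ}. We neither use nor prove an identification with Wagner's descent at those roots.
\end{remark}

\section{A global crystalline comparison for $q$-de Rham cohomology}

We work in derived $\infty$-categories. Tensor products, completions $K^\wedge_f$ and quotients $K/f$ of complexes are derived. For a complex $K$ of $\Z[q]$-modules we write
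$$\widehat K=\prod_pK^\wedge_p,\qquad K_{\Q,m}=(K\otimes\Q)^\wedge_{\Phi_m}.$$
If $K$ is $\Phi_m$-complete, then completing the arithmetic fracture square gives
\begin{equation*}\tag{$*$}
K\simeq\widehat K\times_{\widehat K_{\Q,m}}K_{\Q,m}.
\end{equation*}
We call $K$ \emph{Habiro-complete} if $K\simeq\varprojlim K/(q;q)_n$. This holds when $K$ is $\Phi_m$-complete for some $m$, and it is preserved by limits. Let $\psi^m:\Z[q]\to\Z[q]$ be the finite free map $q\mapsto q^m$. For a $\mu$-complete complex $F$ we put
$$F^{(m)}=(\psi^{m*}F)^\wedge_{\Phi_m},\qquad\text{so that}\qquad F^{(m)}/\Phi_m\simeq(F/\mu)\otimes_\Z\Z[\zeta_m].$$
The letter $R$ denotes a smooth $\Z$-algebra and $\Omega^*$ its de Rham complex, with Hodge filtration $\sigma^{\ge i}\Omega^*$. ``Natural'' means functorial in $R$.

\subsection{The Minkowski ring and its dual}

For $k\ge0$ let
$$b_k=\prod_pp^{e_p(k)},\qquad e_p(k)=\sum_{i\ge0}\Big\lfloor\frac{k}{(p-1)p^i}\Big\rfloor .$$
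Then $b_ib_j$ divides $b_{i+j}$, and a prime $p$ divides $b_{n-1}$ if and only if $p\le n$. For $k\ge1$ put
$$w_k=b_k/b_{k-1}=\prod_{(p-1)\mid k}p^{1+v_p(k)}.$$

\begin{definition}
Let $B\subset\Q[[\mu]]$ be the subring of series $\sum a_k\mu^k/b_k$ with $a_k\in\Z$, and let $B_n$ be its image in $\Q[\mu]/\mu^n$. Inside $\Q((\mu))/\Q[[\mu]]$ define
$$L_n=\bigoplus_{k=1}^n\Z\,b_{k-1}\mu^{-k}\ \subset\ T_n=\mu^{-n}\Z[q]/\Z[q],\qquad L=\bigcup L_n,\qquad T=\bigcup T_n.$$
\end{definition}

Note that $L_0=0$, and that $L_n$ and $T_n$ agree after inverting $n!$. Each $B_n$ is finite free over $\Z$, and hence is a perfect complex over the regular ring $\Z[q]$.

\begin{lemma}\label{mink}
\begin{itemize}
\item[(i)] $L_n$ is a $B_n$-module. It is the largest one contained in $T_n$.
\item[(ii)] For every prime $p$, the substitution $\psi^p$ induces a lift of Frobenius on $B_n$, and $\Phi_p$ is $p$ times a unit of $B_n$.
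\end{itemize}
\end{lemma}

\begin{proof}
For $j<k$, the product of $\mu^j/b_j$ and $b_{k-1}\mu^{-k}$ lies in $L_n$ because $b_jb_{k-1-j}$ divides $b_{k-1}$. Conversely, the residue of $(\mu^{k-1}/b_{k-1})\sum a_i\mu^{-i}$ is $a_k/b_{k-1}$, so every $B$-submodule of $T_n$ lies in $L_n$. This proves (i).

Since $p\mid b_{p-1}$, the element $u=\Phi_p/p=\sum_{i=1}^p\binom pi\mu^{i-1}/p$ lies in $B$. It has constant term $1$, so it is a unit. For $k\ge1$ we get $\psi^p(\mu^k/b_k)=p^ku^k\mu^k/b_k\in pB$. It remains to see that $(\mu^k/b_k)^p\in pB$ as well, which amounts to $e_p(pk)>p\,e_p(k)$. With $j=\lfloor k/(p-1)\rfloor$ we have $e_p(k)=j+v_p(j!)$ and $e_p(pk)=k+j+e_p(k)$. So we need
$$(p-1)j+(p-1)v_p(j!)<k+j.$$
This is clear for $j=0$. For $j\ge1$ it follows from $(p-1)j\le k$ and $(p-1)v_p(j!)<j$.
\end{proof}

\begin{remark}
Locally at $p$, the ring $B_n$ is obtained by adjoining the divided powers of $\mu^{p-1}/p$. Such rings are familiar from Fontaine's description of $A_{\rm cris}$ \cite[\S5.2]{Fon}.
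\end{remark}

\subsection{\v{C}ech-Alexander complexes}\label{CA}

Let $P$ be the polynomial ring over $\Z$ on the underlying set of $R$. Put $P(\nu)=P^{\otimes(\nu+1)}$ and $J(\nu)=\ker(P(\nu)\to R)$. Fix a prime $p$, and let $\varphi$ be the Frobenius lift raising $q$ and each variable to the $p$th power. Let $A_p=\Z_p[[\mu]]$, so $(A_p,(\Phi_p))$ is a bounded prism. We use the following known facts.

\begin{itemize}
\item[(a)] For a bounded prism $(A,I)$, the prismatic envelope of $(A\otimes P(\nu))^\wedge_{(p,I)}$ along the ideal $(I,\varphi(J(\nu)))$ is $(p,I)$-completely flat over $A$, and its formation commutes with base change in $(A,I)$ \cite[Prop.\,3.13, Ex.\,3.14]{BS}. (To apply this, use a finite generating subset of $R$ in place of $R$ and pass to the completed filtered colimit. The kernel is then locally generated by a sequence that is regular modulo $p$, and this persists under $\varphi$ since Frobenius is flat on a polynomial ring.) We write $D(\nu)$ for the envelope over $(A_p,(\Phi_p))$ and $\overline D(\nu)$ for the one over $(\Z_p,(p))$.

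\item[(b)] The ring $\overline D(\nu)$ is the $p$-completed divided power envelope of $P(\nu)$ along $J(\nu)$ \cite[\S2.5]{BS}. Let $J(\nu)^{[i]}$ be its completed divided power filtration. The maps of cosimplicial filtered differential graded algebras
$$\overline D(\bullet)\leftarrow\Omega^*_{\overline D(\bullet)}\to(\Omega^*)^\wedge_p$$
become filtered quasi-isomorphisms upon totalization. This is the double complex argument of \cite[\S2]{BdJ} and \cite[\S4]{Mas}, together with the filtered Poincar\'e lemma \cite[Thm.\,7.2]{BO}. Thus $\Tot J(\bullet)^{[i]}\simeq\sigma^{\ge i}(\Omega^*)^\wedge_p$, naturally and multiplicatively.

\item[(c)] The map $R\to D(\nu)/\Phi_p$ induced by $\varphi$ makes $D(\bullet)$ a cosimplicial object of the prismatic site of $R[\zeta_p]^\wedge_p$ over $A_p$, and
$$\Delta_p:=\Tot D(\bullet)$$
is the prismatic cohomology. Given \'etale coordinates, it is computed by the $p$-completed $q$-de Rham complex \cite[\S16]{BS}. Modulo $\mu$, the endomorphism $\varphi$ of $\Delta_p$ is the crystalline Frobenius.

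\item[(d)] If $\beta$ is the Bockstein operator for $\Phi_p$, then $f_0\,{\rm d}f_1\cdots{\rm d}f_i\mapsto f_0\beta(f_1)\cdots\beta(f_i)$ defines an isomorphism $(\Omega^i)^\wedge_p\otimes\Z[\zeta_p]\simeq{\rm H}^i(\Delta_p/\Phi_p)$. The linearization $\psi^{p*}\Delta_p\to\Delta_p$ of $\varphi$ becomes an equivalence after inverting $\Phi_p$ \cite[Thm.\,1.8(2),(6) and \S4]{BS}.
\end{itemize}

By Lemma \ref{mink}(ii), $(B_n\otimes\Z_p,(p))$ is a bounded prism receiving maps from both $(A_p,(\Phi_p))$ and $(\Z_p,(p))$. Applying (a) to these two maps gives isomorphisms of $P(\nu)\otimes B_n$-algebras
\begin{equation}\label{envelopes}
D(\nu)\otimes_{\Z[q]}B_n\simeq\overline D(\nu)\otimes_\Z B_n.
\end{equation}
No completion is needed, as $B_n$ is perfect over $\Z[q]$. By the universal property of envelopes, these isomorphisms are compatible with change in $n$, $\nu$ and $R$. Totalizing gives
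\begin{equation}\label{padiccomp}
\Delta_p\otimes_{\Z[q]}B_n\simeq(\Omega^*)^\wedge_p\otimes_\Z B_n.
\end{equation}

\subsection{Gluing the primes at $q=1$}

The global $q$-de Rham complex is obtained from the $\Delta_p$ by a fracture square, as in \cite[App.\,A]{Wag}. We repeat the construction in order to keep track of denominators.

\begin{proposition}\label{global}
There is a natural $\mu$-complete $E_\infty$-algebra $\qO$ over $\Z[q]$ with $\qO^\wedge_p\simeq\Delta_p$ for all $p$, equipped with natural equivalences of $B_n$-algebras
\begin{equation}\label{crys}
\qO\otimes_{\Z[q]}B_n\simeq\Omega^*\otimes_\Z B_n
\end{equation}
that are compatible in $n$ and have $p$-completion $(\ref{padiccomp})$. In particular $\qO/\mu\simeq\Omega^*$ and $\qO_{\Q,1}\simeq\Omega^*_\Q[[\mu]]$.
\end{proposition}

\begin{proof}
Put $\Delta=\prod_p\Delta_p$. Tensoring with the perfect complex $B_n$ commutes with products, so (\ref{padiccomp}) gives $\Delta\otimes_{\Z[q]}B_n\simeq\widehat{\Omega}^*\otimes_\Z B_n$. Since $B_n\otimes\Q=\Q[\mu]/\mu^n$, we deduce $\Delta_{\Q,1}\simeq(\widehat\Omega^*\otimes\Q)[[\mu]]$. Define
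$$\qO=\Delta\times_{\Delta_{\Q,1}}\Omega^*_\Q[[\mu]].$$
The two rational corners have vanishing $p$-completion, so $\qO^\wedge_p\simeq\Delta_p$. Tensoring the defining square with $B_n$ gives the arithmetic fracture square of $\Omega^*\otimes_\Z B_n$.
\end{proof}

\begin{remark}
By the proof of Lemma \ref{mink}, the kernel of $B_n\to\Z$ is stable under $x\mapsto x^p/p$ for all $p$, so it has divided powers. By \cite[Thm.\,6.2.1]{Mas}, the right side of (\ref{crys}) is the crystalline cohomology of $\Spec(R)$ over the $\Z$-flat base $B_n$.
\end{remark}

\section{The modified $q$-Hodge complex}

\subsection{Allowing poles along $q=1$}

Tensoring (\ref{crys}) over $B_n$ with $L_n$ and passing to the colimit gives $\qO\otimes_{\Z[q]}L\simeq\Omega^*\otimes_\Z L$.

\begin{definition}\label{Mdef}
Let $\sC\subset\Omega^*\otimes_\Z L$ be the subcomplex whose $i$th term is $\Omega^i\otimes_\Z L_i$. Using the natural map
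$$\sC\to\Omega^*\otimes_\Z L\simeq\qO\otimes_{\Z[q]}L\to\qO\otimes_{\Z[q]}T,$$
define the \emph{modified $q$-Hodge complex} to be
$$\sM=\qO[1/\mu]\times_{\qO\otimes T}\sC.$$
\end{definition}

Since $\qO\otimes T$ is the cone of $\qO\to\qO[1/\mu]$, there is a natural fiber sequence
\begin{equation}\label{Mseq}
\qO\to\sM\to\sC.
\end{equation}
If $R$ has relative dimension at most $d$, then $\mu^d$ kills $\sC$. Hence $\sM$ is $\mu$-complete. Moreover $\sC$ then maps to $\qO\otimes T_d$, so
\begin{equation}\label{Md}
\sM\simeq\mu^{-d}\qO\times_{\qO\otimes T_d}\sC.
\end{equation}
Let $\sR\subset\Omega^*_\Q((\mu))$ be the differential graded subalgebra with $i$th term $\mu^{-i}\Omega^i_\Q[[\mu]]$. Define $\sR_p$ in the same way using $(\Omega^i)^\wedge_p[1/p]$ in place of $\Omega^i_\Q$.

\begin{proposition}\label{fiber}
\begin{itemize}
\item[(i)] Naturally $\sM_{\Q,1}\simeq\sR$ and $(\sM^\wedge_p)_{\Q,1}\simeq\sR_p$.
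\item[(ii)] There is a natural fiber sequence
$$R\to\sM/\mu\to\bigoplus_{k\ge1}\big(\Omega^k\to\Omega^{k+1}/w_k\to\Omega^{k+2}/w_k\to\cdots\big),$$
where $\Omega^i$ is placed in degree $i$. In particular, if $R$ has relative dimension at most $d$ then ${\rm H}^i(\sM/\mu)[1/d!]\simeq\Omega^i[1/d!]$.
\end{itemize}
\end{proposition}

\begin{proof}
For (i), apply the exact functor $(\cdot)_{\Q,1}$ to (\ref{Md}). The result is the preimage in $\mu^{-d}\Omega^*_\Q[[\mu]]$ of the subcomplex of $\Omega^*_\Q\otimes T_d$ with terms $\Omega^i_\Q\otimes T_i$, which is $\sR$. This identification is compatible with enlarging $d$. The same argument works after $p$-completion.

For (ii), the kernel of $\mu$ on $L_i$ is $L_1=\Z\mu^{-1}$ when $i\ge1$. The $\Omega^i$ are $\Z$-flat, so there is a fiber sequence
$$(\sigma^{\ge1}\Omega^*)[1]\to\sC/\mu\to\overline{\sC},$$
where $\overline{\sC}$ has terms $\Omega^i\otimes(L_i/\mu L_i)$. By (\ref{Mseq}), $\sM/\mu$ is the fiber of the map $\sC/\mu\to(\qO\otimes T)/\mu\simeq\Omega^*[1]$. On the submodule $L_1=T_1$, the map in Definition \ref{Mdef} is given by (\ref{crys}) for $n=1$, which is the identification $\qO/\mu\simeq\Omega^*$. So the composite $(\sigma^{\ge1}\Omega^*)[1]\to\Omega^*[1]$ is the inclusion, whose fiber is $R$. This gives a fiber sequence $R\to\sM/\mu\to\overline{\sC}$.

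The basis elements $\ell_k=b_{k-1}\mu^{-k}$ satisfy $\mu\ell_{k+1}=w_k\ell_k$, so
$$L_i/\mu L_i=\Z\ell_i\oplus\bigoplus_{1\le k<i}(\Z/w_k)\ell_k.$$
Decomposing $\overline{\sC}$ according to $k$ gives the stated direct sum. Finally, $\Omega^{k+1}\neq0$ forces $k\le d-1$, and then all prime factors of $w_k$ are at most $d$.
\end{proof}

\subsection{Frobenius and roots of unity of $p$-power order}

For $a\ge1$, the element $\mu$ is a unit in $\Q[q]^\wedge_{\Phi_{p^a}}$. Hence (\ref{Mseq}) gives $(\sM^\wedge_p)_{\Q,p^a}\simeq(\Delta_p)_{\Q,p^a}$. We now show that this complex already has the shape that we imposed by hand at $q=1$.

\begin{proposition}\label{theta}
For $a\ge1$, the $\psi^{p^a}$-semilinear map
$$\varphi^a:(\Omega^*)^\wedge_p[1/p][[\mu]]\simeq(\Delta_p)_{\Q,1}\to(\Delta_p)_{\Q,p^a}$$
extends to a natural semilinear map of $E_\infty$-algebras $\theta_{p^a}:\sR_p\to(\Delta_p)_{\Q,p^a}$. The linearization $\sR_p^{(p^a)}\to(\Delta_p)_{\Q,p^a}$ is an equivalence.
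\end{proposition}

\begin{proof}
First let $a=1$, and drop the index $\nu$ from the notation. By (\ref{envelopes}) we have $D_{\Q,1}=\overline D[1/p][[\mu]]$. Let $\Fil^n$ be the ideal of series $\sum c_k\mu^k$ with $c_k\in J^{[n-k]}[1/p]$ for all $k<n$. Since $\varphi(\mu)=\mu\Phi_p$, Frobenius induces a ring map $\varphi:D_{\Q,1}\to D_{\Q,p}$. We claim that
\begin{equation}\label{filt}
\varphi(\Fil^n)\subset\Phi_p^n\,D_{\Q,p}.
\end{equation}
It suffices to show that for each $i\ge1$ the composite ring map
$$\overline D\to D\otimes_{\Z[q]}B_i\subset(D/\mu^i)[1/p]\stackrel{\varphi}{\to}(D/\Phi_p^i)[1/p]$$
kills $J^{[i]}$. It carries $x\in J$ to $\varphi(x)$, which lies in $\Phi_pD$. The target is a $\Q$-algebra, so the map kills each product $x_1^{[i_1]}\cdots x_r^{[i_r]}$ with $\sum i_j\ge i$. Its image lies in $b_{i-1}^{-1}(D/\Phi_p^i)$, which is $p$-adically separated by \S\ref{CA}(a). So it also kills the $p$-adic closure of the ideal generated by these products, and (\ref{filt}) follows.

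In $D_{\Q,p}$ the element $\varphi(\mu)$ is a unit multiple of the nonzerodivisor $\Phi_p$. By (\ref{filt}), $\varphi$ therefore extends uniquely to a ring map
$$\bigcup_n\mu^{-n}\Fil^n\to D_{\Q,p}.$$
This is cosimplicial and natural. By \S\ref{CA}(b), applied to each coefficient of $\mu$, the totalization of the source is $\sR_p$. We obtain $\theta_p$.

By completeness, it is enough to show that the linearization of $\theta_p$ is an equivalence modulo $\Phi_p$. There it induces a map of graded rings
$$\bigoplus_i\mu^{-i}(\Omega^i)^\wedge_p\otimes\Q(\zeta_p)\to{\rm H}^*(\Delta_p/\Phi_p)[1/p]$$
commuting with the Bockstein operators for $q^p-1$. In degree $0$ it sends the class of $x\in P$ to that of $\varphi(x)$, so it is the structure map in \S\ref{CA}(c). On the source, the Bockstein of $f$ is $\mu^{-1}{\rm d}f$. On the target, it is $(\zeta_p-1)^{-1}\beta(f)$. Thus in degree $i$ our map is $(\zeta_p-1)^{-i}$ times the isomorphism in \S\ref{CA}(d).

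For $a\ge2$ put $\theta_{p^a}=\varphi\circ\theta_{p^{a-1}}$. We have $\psi^p(\Phi_{p^{a-1}})=\Phi_{p^a}$, and $\Phi_p$ is a unit in $\Q[q]^\wedge_{\Phi_{p^a}}$. So by \S\ref{CA}(d) the linearization of $\varphi:(\Delta_p)_{\Q,p^{a-1}}\to(\Delta_p)_{\Q,p^a}$ is an equivalence, and we conclude by induction.
\end{proof}

\section{Descent to the Habiro ring}

\subsection{The main theorem: statement and construction}

From now on $X$ is a smooth separated $\Z$-scheme of finite type, of relative dimension at most $d$. For a functor $F$ of $R$, let $\RG(X,F)$ be the limit of its values on the affine opens of $X$. All of our functors satisfy descent for finite Zariski covers. Indeed, this is clear for the $\Omega^i$, it can be checked modulo $\mu$ for $\qO$, and it is preserved by exact operations. So $\RG(X,\cdot)$ is computed by a finite \v{C}ech limit and commutes with every operation used below.

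For $p\nmid e$, put $A_{p,e}=\Z[q]^\wedge_{(p,\Phi_e)}$. It is finite \'etale over $A_p$ via $\psi^e$.

\begin{theorem}\label{main}
There is a contravariant functor $X\mapsto\RH(X)$ to Habiro-complete complexes, satisfying Zariski descent, with the following properties. All maps are natural in $X$.
\begin{itemize}
\item[(i)] If $X$ is proper over $\Z[1/N]$, then $\RH(X)$ is a perfect complex of $\HH_N$-modules.
\item[(ii)] We have $\RH(X)^\wedge_\mu\simeq\RG(X,\sM)$. So there is a map $\RG(X,\qO)\to\RH(X)^\wedge_\mu$ whose cone $\RG(X,\sC)$ is killed by $\mu^d$.
\item[(iii)] For every prime $p$ and every $e$ prime to $p$, there is a map
$$\RG(X,\Delta_p)\otimes_{A_p,\psi^e}A_{p,e}\to\RH(X)^\wedge_{(p,\Phi_e)}$$
whose cone is killed by $\Phi_e^d$.
\item[(iv)] For every $m\ge1$ we have $\RH(X)_{\Q,m}\simeq\RG(X,\sR)^{(m)}$ and
$$\RH(X)\otimes_{\Z[q]}\Z[\zeta_m,1/m]\simeq\RG(X,\sM/\mu)\otimes_\Z\Z[\zeta_m,1/m],$$
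where $\sM/\mu$ is as described in Proposition $\ref{fiber}$.
\end{itemize}
\end{theorem}

In this subsection we construct the functor and prove (ii)--(iv). Part (i) is proved in \S\ref{finsec}.

A \emph{gluing datum} is a $\mu$-complete complex $F$ together with a $\psi^{p^a}$-semilinear map
$$\theta_{p^a}:F_{\Q,1}\to(F^\wedge_p)_{\Q,p^a}$$
for each prime power $p^a>1$. No compatibility among these maps is required. Given a gluing datum, put
$$\Pi=\prod_{(p,e),\ p\nmid e}(F^{(e)})^\wedge_p.$$
The factor indexed by $(p,e)$ is $F^\wedge_p\otimes_{A_p,\psi^e}A_{p,e}$. It is $\Phi_m$-complete if $e$ is the prime-to-$p$ part of $m$, and otherwise $\Phi_m$ acts invertibly on it. Therefore
\begin{equation}\label{Pim}
\Pi^\wedge_{\Phi_m}\simeq\prod_{p\nmid m}(F^{(m)})^\wedge_p\ \times\prod_{p\mid m}(F^{(m/p^{v_p(m)})})^\wedge_p.
\end{equation}
We define a map
$$g_m:(F^{(m)})_{\Q,m}=(F_{\Q,1})^{(m)}\to\Pi_{\Q,m}$$
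as follows. Into the first product in (\ref{Pim}), it is induced by the completion maps of $F^{(m)}$. The second product is finite, so it remains to treat one prime $p\mid m$ at a time. Write $m=ep^a$ with $p\nmid e$. We linearize $\theta_{p^a}$, pull back along $\psi^e$, and complete at the factor $\Phi_m$ of $\psi^e(\Phi_{p^a})$. This gives the required map $(F_{\Q,1})^{(m)}\to((F^{(e)})^\wedge_p)_{\Q,m}$.

\begin{definition}
Using the maps $g_m$, put
$$\Gl(F)=\Pi\times_{\prod_m\Pi_{\Q,m}}\prod_m(F_{\Q,1})^{(m)}.$$
\end{definition}

\begin{lemma}\label{glue}
The complex $G=\Gl(F)$ is Habiro-complete. For $p\nmid e$ and $m\ge1$ we have, functorially in the gluing datum,
$$G^\wedge_{(p,\Phi_e)}\simeq(F^{(e)})^\wedge_p,\qquad G_{\Q,m}\simeq(F_{\Q,1})^{(m)},\qquad (G[1/m])^\wedge_{\Phi_m}\simeq(F^{(m)}[1/m])^\wedge_{\Phi_m}.$$
In particular $G^\wedge_\mu\simeq F$.
\end{lemma}

\begin{proof}
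Each factor of each corner is complete at some cyclotomic polynomial, so $G$ is Habiro-complete. On the rational factors of index different from $m$, the element $\Phi_m$ acts invertibly. Hence
\begin{equation}\label{Gm}
G^\wedge_{\Phi_m}\simeq\Pi^\wedge_{\Phi_m}\times_{\Pi_{\Q,m}}(F_{\Q,1})^{(m)}.
\end{equation}
Completing at $p$ kills the two rational corners, which gives the first formula. Applying $(\cdot)_{\Q,m}$ turns $\Pi^\wedge_{\Phi_m}\to\Pi_{\Q,m}$ into an equivalence, which gives the second. Finally, invert $m$ and complete at $\Phi_m$. The factors of (\ref{Pim}) with $p\mid m$ then map by equivalences to the corresponding factors of $\Pi_{\Q,m}$, so they can be dropped from the fiber product. What is left is the square $(*)$ for $(F^{(m)}[1/m])^\wedge_{\Phi_m}$.
\end{proof}

By Propositions \ref{fiber} and \ref{theta}, the maps
$$\sM_{\Q,1}\simeq\sR\to\sR_p\stackrel{\theta_{p^a}}{\longrightarrow}(\Delta_p)_{\Q,p^a}\simeq(\sM^\wedge_p)_{\Q,p^a}$$
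make $\sM$ a gluing datum, naturally in $R$. We define
$$\sH=\Gl(\sM),\qquad\RH(X)=\RG(X,\sH).$$
Parts (ii)--(iv) of Theorem \ref{main} follow from Lemma \ref{glue} and (\ref{Mseq}). For (iii), note that $\psi^e(\mu)=q^e-1$ is a unit multiple of $\Phi_e$ in $A_{p,e}$.

\subsection{The main theorem: proof of finiteness}\label{finsec}

Put $S=\Z[1/N][q]$, $f_n=(q;q)_n$ and $S_n=S/f_n$, with $f_0=1$. The kernels of the maps $S_{n+1}\to S_n$ are not contained in the Jacobson radical, so Nakayama's lemma does not apply. The next lemma replaces it.

\begin{lemma}\label{perf}
Let $K$ be a Habiro-complete complex of $S$-modules such that each $K/\Phi_m$ is perfect over $\Z[1/N]$. Suppose there are integers $a\le b$ and $r$ such that, for every closed point $x$ of every $\Spec(S_n)$, the cohomology of $K\otimes_Sk(x)$ lies in degrees $[a,b]$ and has total dimension at most $r$. Then $K$ is perfect over $\HH_N$.
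\end{lemma}

\begin{proof}
The complex $K/f_n$ is a finite extension of complexes $K/\Phi_m$, so it has bounded finitely generated cohomology. By the hypothesis on fibers, it is perfect over $S_n$ with Tor-amplitude in $[a,b]$. The modules $G_n={\rm H}^b(K/f_n)$ satisfy $G_{n+1}/f_nG_{n+1}=G_n$ and are locally generated by $r$ elements.

We claim that any generators $x_1,\dots,x_{2r}$ of $G_n$ lift to generators of $G_{n+1}$. Arbitrary lifts generate at the points of $V(f_n)$. The complement $W$ of $V(f_n)$ in $\Spec(S_{n+1})$ is topologically a dense open subset of $\Spec\Z[1/N][\zeta_{n+1}]$. Pick a closed point of $W$, and change $x_1,\dots,x_r$ by elements of $f_nG_{n+1}$ so that they generate there. They then generate at all but finitely many closed points of $W$. By the Chinese remainder theorem, we can change $x_{r+1},\dots,x_{2r}$ by elements of $f_nG_{n+1}$ so that they generate at these remaining points. This proves the claim.

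Start from $G_0=0$. Since ${\rm H}^b(K)\to\varprojlim G_n$ is surjective, the claim gives a map $\HH_N^{2r}[-b]\to K$ inducing surjections $S_n^{2r}\to G_n$ for all $n$. If $a<b$, its cone satisfies the hypotheses with $(a,b-1,3r)$ in place of $(a,b,r)$. So by induction we may assume $a=b$. Then each $G_n$ is projective, and $K=(\varprojlim G_n)[-b]$. A section of $S_n^{2r}\to G_n$ lifts to a section of $S_{n+1}^{2r}\to G_{n+1}$, because $G_{n+1}$ is projective and $f_nS_{n+1}^{2r}\to f_nG_{n+1}$ is surjective. Hence $\varprojlim G_n$ is a direct summand of $\HH_N^{2r}$.
\end{proof}

Now let $X$ be proper over $\Z[1/N]$ and put $K=\RH(X)$. By Proposition \ref{fiber}(ii), the complex $K_1=\RG(X,\sM/\mu)$ is perfect over $\Z[1/N]$. A closed point $x$ of $\Spec(S_n)$ of characteristic $p$ lies on $V(\Phi_e)$ for some $e$ prime to $p$. So Theorem \ref{main}(iv) gives $K\otimes_Sk(x)\simeq K_1\otimes_\Z k(x)$, and the uniform bounds in Lemma \ref{perf} hold.

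It remains to show that $K_m=K/\Phi_m$ is perfect over $\Z[1/N]$. By faithfully flat descent, it suffices to treat $K_m[1/m]$ and the complexes $K_m\otimes\Z_p$ for $p\mid m$ with $p\nmid N$. The first is perfect by Theorem \ref{main}(iv).

For the others, write $m=ep^a$ with $p\nmid e$. The complex $\RG(X,\sM^\wedge_p)$ is $(p,\mu)$-complete with perfect reduction, so it is perfect over $A_p$. By Lemma \ref{glue},
$$(K_m)^\wedge_p\simeq\RG(X,\sM^\wedge_p)\otimes_{A_p,\psi^e}(\Z_p\otimes\Z[\zeta_m]),$$
and this is perfect over $\Z_p$. So it is enough to show that $K_m\otimes\Z_p\to(K_m)^\wedge_p$ is an equivalence. This is automatic modulo $p$. After inverting $p$, by (\ref{Gm}) and the definition of $g_m$, the map is the composite
$$\big(\RG(X,\sR)^{(m)}/\Phi_m\big)\otimes_\Q\Q_p\to\RG(X,\sR_p)^{(m)}/\Phi_m\to(K_m)^\wedge_p[1/p].$$
The second arrow is an equivalence by Proposition \ref{theta}. The first is obtained from the maps $\RG(X,\Omega^i)\otimes\Z_p\to\RG(X,\Omega^i)^\wedge_p$ by shifting, summing and tensoring with $\Q(\zeta_m)$. These maps are equivalences since $X$ is proper. This completes the proof of Theorem \ref{main}. \qed

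\begin{corollary}\label{descent}
There is a functor from smooth separated $\Z$-schemes of finite type to Habiro-complete complexes whose completion at $q=1$ is $\RG(X,\qO)$. It satisfies parts {\rm(i)} and {\rm(iii)} of Theorem $\ref{main}$, and part {\rm(iv)} for $m>1$.
\end{corollary}

\begin{proof}
Take the fiber of $\RH(X)\to\RG(X,\sM)\to\RG(X,\sC)$. Its $\mu$-completion is $\RG(X,\qO)$ by (\ref{Mseq}), which also gives (iii) for $e=1$. The complex $\RG(X,\sC)$ is killed by $\mu^d$, so it does not affect (iii) for $e>1$ or (iv) for $m>1$. When $X$ is proper over $\Z[1/N]$, this complex is perfect over $S$ and equal to its base change to $\HH_N$. This gives (i).
\end{proof}

\begin{corollary}\label{etale}
Let $X$ be proper over $\Z[1/N]$ and let $p\nmid N$ be any prime. Map $\HH_N\to A_p\to A_{\rm inf}(\mathcal O_{\mathbf C_p})$ by $q\mapsto[\epsilon]$, where $\epsilon$ is a compatible system of primitive $p$-power roots of unity. Then naturally
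$$\RH(X)\otimes_{\HH_N}A_{\rm inf}[1/\mu]\simeq\RG_{\text{\rm\'et}}(X_{\mathbf C_p},\Z_p)\otimes_{\Z_p}A_{\rm inf}[1/\mu].$$
\end{corollary}

\begin{proof}
By Theorem \ref{main}(i),(iii), the left side is $\RG(X,\Delta_p)\otimes_{A_p}A_{\rm inf}[1/\mu]$. By base change and \cite[Thm.\,17.2]{BS}, this is $A_{\rm inf}$-cohomology with $\mu$ inverted. Now apply \cite[Thm.\,1.8(iv)]{BMS}.
\end{proof}

\begin{example}
Let $R$ be finite \'etale over $\Z[1/N]$. Then $\sC=0$ and $\Delta_p=R^\wedge_p[[\mu]]$, and by the proof above $\sH$ is a finite projective $\HH_N$-module. Its elements are families $(h_m)$ with $h_m\in R_\Q[q]^\wedge_{\Phi_m}$, subject to the following condition. For $p\nmid eN$, the series $h_e$ is $p$-integral, and its re-expansion at $\zeta_{ep^a}$ is obtained from $h_{ep^a}$ by applying the $a$th power of the Frobenius of $R^\wedge_p$. This is the Frobenius gluing of \cite{GSWZ}.
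\end{example}

\begin{example}
For $X=\mathbf P^n_\Z$, the $q$-de Rham cohomology is free of rank one in each degree $2i\le2n$ and vanishes otherwise, and $\RG(X,\sC)=\bigoplus_{i\le n}L_i[-2i]$. Since $L_i$ is stable under the units of $B$, we get
$${\rm H}^{2i}(\mathbf P^n,\sM)\simeq\Z[[\mu]]+\sum_{k=1}^i\Z\,b_{k-1}\mu^{-k}\subset\Z((\mu)).$$
For $i=2$ this is isomorphic to the non-principal ideal $(2,q-1)$. At a prime $p$, freeness first fails for $i=p$.
\end{example}

\subsection{Products}

\begin{proposition}\label{products}
There is a natural graded $E_\infty$-algebra $(\sH_n)_{n\ge0}$ of Habiro-complete complexes, defined for all smooth $R$. For $R$ of relative dimension at most $n$, with $n\ge1$, there is a natural map $\sH\to\sH_n$ whose cone is killed by $b_{n-1}^2$. The multiplication is compatible with those of $\Delta_p[1/\mu]$ and $\sR$.
\end{proposition}

\begin{proof}
Filter the differential graded algebra $\Omega^*_B=\varprojlim_r\Omega^*\otimes B_r$ by letting $\Fil^n$ consist, in degree $i$, of the series $\sum\omega_k\mu^k/b_k$ with $\omega_k=0$ for $k<n-i$. By (\ref{crys}) we have a map of $E_\infty$-algebras $\qO\to\Omega^*_B$. So the complexes
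$$\sM_n=\mu^{-n}\big(\qO\times_{\Omega^*_B}\Fil^n\big)$$
form a graded $E_\infty$-algebra. Here the formal factor $\mu^{-n}$ specifies the map $\sM_n\to\qO[1/\mu]$. Let $\sC_n\subset\Omega^*\otimes\mu^{-n}B_n$ be the subcomplex of elements having a pole of order at most $i$ in degree $i$. Then
\begin{equation}\label{Mn}
\sM_n\simeq\mu^{-n}\qO\times_{\qO\otimes\mu^{-n}B_n}\sC_n.
\end{equation}
It follows that $(\sM_n)_{\Q,1}=\sR\cap\mu^{-n}\Omega^*_\Q[[\mu]]$ and $((\sM_n)^\wedge_p)_{\Q,p^a}\simeq(\Delta_p)_{\Q,p^a}$ for $a\ge1$. Restricting the maps of Proposition \ref{theta} makes each $\sM_n$ a gluing datum, multiplicatively in $n$. The functor $\Gl$ is built from base change, completion and limits. Hence the $\sH_n=\Gl(\sM_n)$ form a graded $E_\infty$-algebra with the stated compatibilities.

Now suppose $R$ has relative dimension at most $n$. The inclusions $T_n\subset\mu^{-n}B_n$ and $\sC\subset\sC_n$ map (\ref{Md}), with $d=n$, to (\ref{Mn}). This gives a map of gluing data $\sM\to\sM_n$. On the coefficient of $\mu^{-k}$, the two inclusions have indices $b_{n-k}$ and $b_{k-1}b_{n-k}$, and both divide $b_{n-1}$. So the cone of $\sM\to\sM_n$ is killed by $b_{n-1}^2$. For this cone $\Gl$ reduces to $\Pi$, so the same bound holds for $\sH\to\sH_n$.
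\end{proof}

\section{Torsion at small primes is unavoidable}

\subsection{Statement and a cosimplicial scheme}

Fix a prime $p$. Write $A=A_p$, and let $U$ be the complement of the closed point in $\Spec(A)$. For $X$ proper over $\Z[1/N]$ with $p\nmid N$, put
$$\Delta(X)=\RG(X,\Delta_p),\qquad M(X)=\RG(X,\sM^\wedge_p)=\RH(X)\otimes_{\HH_N}A.$$
The restriction $M(X)|_U$ does not involve the lattice $L$. It is prismatic cohomology away from $\mu=0$, and its completion at the point $(\mu)\in U$ is $\RG(X,\sR_p)$. One might hope to extend it across the closed point in some other way, so that the closed fiber has the size of Hodge cohomology. For an abelian scheme this would force the cohomology modules to be free.

\begin{theorem}\label{nogo}
There is an elliptic curve $E$ over some $\Z[1/N]$, with $p\nmid N$, having the following property. Let $F$ be a contravariant functor, from the full subcategory of $\Z[1/N]$-schemes on $E^0,E^1,\dots,E^p$, to the $\infty$-category of perfect complexes over $A$. If $F|_U\simeq M|_U$ as functors, then some module ${\rm H}^j(F(E^k))$ is not free.
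\end{theorem}

For $k<p$, Proposition \ref{fiber} shows that the closed fiber of $M(E^k)$ is no larger than its generic fiber, so $M(E^k)$ has free cohomology. Thus $p$ is the exact dimension in which the obstruction first appears.

To define $E$, let $(a_3,a_4)=(1,0)$ if $p\ne3$, and $(a_3,a_4)=(0,1)$ if $p=3$. Put $a_1=a_4p^3-a_3p^2$. The curve
$$E:\ y^2+a_1xy+a_3y=x^3+a_4x$$
has good reduction at $p$, and we let $N$ be the absolute value of its discriminant. The rational point $Q=(p^{-2},p^{-3})$ extends to a section that is congruent to the origin $O$ modulo $p$. In the parameter $t=-x/y$ we have $t(Q)=-p$, and the invariant differential is $\omega=(1+a_1t+\cdots){\rm d}t\in\Z[[t]]{\rm d}t$. Since $p\mid a_1$ and $v_p(p^n/n)\ge2$ for $n\ge3$,
\begin{equation}\label{ell}
\ell:=\int_O^Q\omega\quad\text{satisfies}\quad v_p(\ell)=1.
\end{equation}

We use the cosimplicial model for paths from $O$ to $Q$, due to Wojtkowiak and Beilinson; see \cite[\S3]{DG}. Its $k$th term is $E^k$. The cofaces insert $O$ at the start, repeat a coordinate, or insert $Q$ at the end, and the codegeneracies omit a coordinate. For a contravariant functor $F$, let $K(F)$ be the colimit of $F(E^k)$ over the opposite of the simplex category truncated at $k\le p$. Its skeletal filtration \cite[\S1.2.4]{HA} gives a spectral sequence
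\begin{equation}\label{ss}
{\rm E}^1_{k,j}={\rm H}^j(F(E^k))/(\text{degenerate classes})\ \Rightarrow\ {\rm H}^{j-k}(K(F)),\qquad 0\le k\le p.
\end{equation}
We call the image in ${\rm E}^1_{p,p}$ of a class in ${\rm H}^0(K(F))$ its \emph{leading term}.

\subsection{Proof of Theorem \ref{nogo}}

Suppose that all ${\rm H}^j(F(E^k))$ are free. We will use that a finite free $A$-module is the module of its sections over $U$.

\medskip\noindent\emph{Step 1: the cohomology of $E^k$.}
By (\ref{padiccomp}), the fibers of $\Delta(E^k)$ at the closed point and at the generic point of $\Spec(A)$ have the same Betti numbers. So its cohomology is free. Reducing modulo $\mu$ shows that ${\rm H}^*(\Delta(E^k))=(\wedge^*V)^{\otimes k}$ as a ring, where $V={\rm H}^1(\Delta(E))$.

Put $V'={\rm H}^1(F(E))\subset V[1/\mu]$. The free modules ${\rm H}^*(F(E^k))$ and $(\wedge^*V')^{\otimes k}$ agree after inverting $\mu$. By Hodge degeneration, the completion of the former at $(\mu)\in U$ is $\sum_i\mu^{-i}\Fil^i{\rm H}^*_{\rm dR}(E^k_{\Q_p})[[\mu]]$. The Hodge filtration on ${\rm H}^*_{\rm dR}(E^k_{\Q_p})$ is induced by that on ${\rm H}^1_{\rm dR}(E_{\Q_p})$, so the two modules agree at $(\mu)$ as well. They therefore agree on $U$, and
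$${\rm H}^*(F(E^k))=(\wedge^*V')^{\otimes k}.$$
Let $\tilde\omega\in V$ lift $\omega$. Then $\tilde\omega/\mu$ is a section of $V'$ over $U$, so it lies in $V'$.

\medskip\noindent\emph{Step 2: the spectral sequence.}
By Step 1, the first page of (\ref{ss}) for $F$ is the normalized bar complex of $\wedge^*V'$, truncated at length $p$. The homology of the full bar complex of an exterior algebra is concentrated in bidegrees $(k,k)$, where it is the free module of symmetric tensors. So ${\rm E}^2_{k,j}=0$ unless $j=k$, or $k=p$ and $j>p$. There is no room for further differentials. Hence there is a class $\eta\in{\rm H}^0(K(F))$ with leading term $(\tilde\omega/\mu)^{\otimes p}$. The same argument with $V$ in place of $V'$ shows that $Y={\rm H}^0(K(\Delta))$ is a finite free $A$-module.

\medskip\noindent\emph{Step 3: a class on which Frobenius is divisible.}
In relative dimension at most $p$, (\ref{Md}) gives a natural map $\mu^p:M\to\Delta$. It carries $\eta|_U$ to a section of $Y$ over $U$, that is, to an element $\xi\in Y$. The leading term of $\xi$ is $\tilde\omega^{\otimes p}$.

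Completing at $(\mu)$, we may view $\eta$ as a class in ${\rm H}^0(K(\RG(\cdot,\sR_p)))$. By Proposition \ref{theta}, we have $\varphi(\xi)=\varphi(\mu)^p\,\theta_p(\eta)$ in the $\Phi_p$-adic completion of $Y[1/p]$. Since $Y$ is free, it follows that $\varphi(\xi)\in\Phi_p^pY$. Now $\Phi_p\equiv p\bmod\mu$, so the image $\bar\xi$ of $\xi$ in $\overline Y={\rm H}^0(K(\Delta/\mu))$ satisfies
\begin{equation}\label{div}
\varphi(\bar\xi)\in p^p\,\overline Y.
\end{equation}

Here $\Delta/\mu$ is de Rham cohomology over $\Z_p$, and we can identify $\bar\xi$ rationally. Multiplication by $\mu^p$ followed by reduction modulo $\mu$ carries $\sR_p$ into the subcomplex of $p$-forms. There are no nonzero $p$-forms on $E^k$ for $k<p$. So in $\overline Y[1/p]$ the class $\bar\xi$ is represented by a global $p$-form on $E^p$. By its leading term, this form is $\omega^{\boxtimes p}={\rm pr}_1^*\omega\wedge\dots\wedge{\rm pr}_p^*\omega$.

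\medskip\noindent\emph{Step 4: an iterated integral.}
As $O\equiv Q\bmod p$, the origins define a map from the constant cosimplicial scheme $\Spec(\mathbf F_p)$ to $E^\bullet_{\mathbf F_p}$. Pullback in crystalline cohomology gives a linear map $\lambda:\overline Y\to\Z_p$ with $\lambda\circ\varphi=\lambda$. By (\ref{div}),
$$\lambda(\bar\xi)\in p^p\Z_p.$$

To compute $\lambda$, restrict forms to the $p$-completed divided power envelopes $\Z_p\langle t_1,\dots,t_k\rangle^\wedge$ of these $\mathbf F_p$-points. The de Rham complex of each envelope resolves $\Z_p$, and hence so does the normalized total complex over $k\le p$. So $\lambda$ is computed by any $\Z_p$-linear chain map from this total complex to $\Z_p$ that sends $1$ to $1$. By Stokes' formula, one such map is given, with suitable signs, by iterated integration of $k$-forms on the $k$th envelope over $0\le t_1\le\dots\le t_k\le t(Q)$. These integrals lie in $\Z_p$, because $t^{[n+1]}$ is a primitive of $t^{[n]}$ and $t(Q)\in p\Z_p$. Therefore
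$$\lambda(\bar\xi)=\pm\int_{0\le t_1\le\dots\le t_p\le t(Q)}\omega^{\boxtimes p}=\pm\frac{\ell^{\,p}}{p!}.$$
By (\ref{ell}) this has valuation $p-1$, a contradiction. \qed

\begin{remark}
In particular, no functor $F$ as in Theorem \ref{nogo} can both satisfy the K\"unneth formula and have free cohomology on $E$. The missing power of $p$ in Step 4 is the one lost in Mazur's estimate \cite{Maz} for Frobenius on the $p$th step of the Hodge filtration. For earlier obstructions, which concern affine schemes and finer requirements on the reductions, see \cite[Thm.\,5.1]{WagW} and \cite[\S1.2]{Wag}.
\end{remark}

\end{document}
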